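# How few automorphisms can a finite group have? Sharp forms of the Ledermann–Neumann theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The least number of automorphisms of a group of order $p^n$ is $p^{\Theta(n^{3/4})}$, uniformly in the prime $p$. For powerful groups it is $p^{\Theta(n^{4/5})}$. For every $p$ and all large $h$, we also determine exactly the least $g$ such that $p^g\mid |G|$ forces $p^h\mid|\operatorname{Aut}G|$ for all finite groups $G$. Finally, the largest order of a finite group with at most $x$ automorphisms is $x^{\frac12\log_3x+O(1)}$.

## 1. Introduction

In 1956 Ledermann and Neumann [LN] proved that the order of a finite group $G$ is bounded in terms of $|\operatorname{Aut}G|$. Confirming a conjecture of Scott [Sc], they also bounded the $p$-part $|G|_p$ in terms of $|\operatorname{Aut}G|_p$. We determine the true size of these bounds. Define:

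- $a_p(n)$, the minimum of $\log_p|\operatorname{Aut}G|$ over groups of order $p^n$;
- $g_p(h)$, the least $g$ such that $p^g\mid|G|$ implies $p^h\mid|\operatorname{Aut}G|$ for every finite group $G$;
- $f(x)$, the largest order of a finite group with at most $x$ automorphisms.

### Previous results

Green [Gr] proved $g_p(h)\le\frac12h^2+O(h)$, and Howarth [Ho] and Hyde [Hy] improved the lower-order terms. González-Sánchez and Jaikin-Zapirain [GJ, §4] note that only minor improvements of Green's bound had been found. Summing that bound over the primes gives $f(x)\le x^{\frac12\log_2x+O(1)}$.

For $p$-groups, the best lower bound we know of is $a_p(n)\ge\lfloor\sqrt{7n}\rfloor$ for $n\ge252$, due to Burmester and Exarchakos (1988; see [GOR, §1]). In the other direction, [GJ] showed that $\liminf a_p(n)/n\le 40/41$. This disproved the conjecture that $|G|$ divides $|\operatorname{Aut}G|$ for nonabelian $p$-groups. Recently Gan, Omirov and Ruan [GOR] proved that $\liminf a_p(n)/n=0$ for $p\ge7$, answering Problem 20.26 of the Kourovka Notebook. These results leave the growth of $a_p(n)$ undetermined between $\sqrt n$ and $n$.

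### New results

Put $q=p^\epsilon$, where $\epsilon=1$ for odd $p$ and $\epsilon=2$ for $p=2$. A finite $p$-group $G$ is *powerful* if $G'\le G^q$.

**Theorem A.** *There is an absolute constant $C$ such that the following hold for every prime $p$ and every $n\ge2$.*

1. *Every group $G$ of order $p^n$ has $|\operatorname{Aut}G|_p\ge p^{n^{3/4}/6}$. Some group of order $p^n$ has $|\operatorname{Aut}G|\le p^{Cn^{3/4}}$.*
2. *Every powerful group $G$ of order $p^n$ has $|\operatorname{Aut}G|_p\ge p^{n^{4/5}/6}$. Some powerful group of order $p^n$ has $|\operatorname{Aut}G|\le p^{Cn^{4/5}}$.*

Thus $a_p(n)=\Theta(n^{3/4})$, and the analogue of $g_p(h)$ for $p$-groups has order $h^{4/3}$. For arbitrary finite groups the answer is different, and we find it exactly.

**Theorem B.** *For odd $p$ and $h\ge6$,*
$$g_p(h)=\binom h2+1.$$
*For all sufficiently large $h$, $g_2(h)=\lceil h/2\rceil^2$.*

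**Theorem C.** *As $x\to\infty$, $f(x)=x^{\frac12\log_3x+O(1)}$.*

The classification of finite simple groups is used only for the upper bound on $g_2$ and, through it, for the upper bound in Theorem C.

### Method

The construction for Theorem A is loosely related to an idea of Glasby, Ribeiro and Schneider [GRS]. They turn certain powerful groups of exponent $p^2$ into anti-commutative algebras with product $[x,y]^{1/p}$. The algebra can be perfect although the group is nilpotent, and it controls the automorphisms of the group up to central automorphisms. They produce such algebras from $\mathrm{SL}_2$-equivariant maps on exterior squares.

We work over $\mathbb Z/p^e$ with groups corresponding to a perfect algebra $\mathfrak{sl}_2\oplus V^m\oplus W$. Here $V$ is the natural module and $W$ is a quotient of $\Lambda^2(V^m)$ with trivial action and rank $\binom m2$. Perfectness keeps the exponent of $G/G'$ bounded, so there are few central automorphisms even though the centre is very large. Perfect Lie algebras with nonzero centre also underlie [GJ] and [GOR].

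The lower bounds follow the classical use of central automorphisms and Schur multipliers in [LN, Gr, Hy]. The new ingredient is Proposition 3, a bound for quotients of the multiplier that have small rank.

## 2. Preliminaries

Groups are finite unless stated otherwise. Write $v(X)=\log_p|X|_p$. Let $d(X)$ be the minimal number of generators of $X$, and let $M(X)=H_2(X,\mathbb Z)$ be its Schur multiplier. We use the following standard facts; see [Br, Ka].

**(M1)** For $N\le Z(X)$ there is an exact sequence
$$N\otimes X^{\rm ab}\to M(X)\to M(X/N)\to N\to X^{\rm ab}.$$
In particular, $N\cap X'$ is a quotient of $M(X/N)$. Induction with $|N|=p$ gives $|M(P)|\le|P|^{d(P)}$ for every $p$-group $P$.

**(M2)** If $Y\le X$, the image of $M(Y)$ in $M(X)$ contains $|X:Y|\,M(X)$. Hence the $p$-part of $M(X)$ is a quotient of the multiplier of a Sylow $p$-subgroup.

**(M3)** Let $N\trianglelefteq X$, and let $K$ be the kernel of $M(X)\to M(X/N)$. By the Lyndon–Hochschild–Serre spectral sequence, $K$ has a subgroup $K_0$ which is a quotient of the coinvariants $M(N)_X$, and $K/K_0$ is a quotient of $H_1(X/N,N^{\rm ab})$. If $N$ is abelian, then $M(N)=\Lambda^2N$. In particular, $p^2K=0$ when $N$ is an elementary abelian $p$-group.

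**(M4)** Let $|P|=p^a$. Then $\exp M(P)\le p^{a/2}$ (Schur) and $v(M(P))\le\binom a2$ [Gr]. If $P$ is not elementary abelian, then $v(M(P))\le\binom{a-1}2+1$. This last bound is due to Niroomand [Ni] for nonabelian $P$, and follows from $M(P)=\Lambda^2P$ for abelian $P$.

### Standing notation

Given $G$, write $G=A\times H$, where $A$ is abelian and $H$ has no nontrivial abelian direct factor. Let $Z$ be the Sylow $p$-subgroup of $Z(H)$, and put
$$Q=H/Z,\qquad D=Z\cap H',$$
$$s=v(A),\quad a=v(Q),\quad b=v(Z/D),\quad r=d(Z),\quad h_0=v(\operatorname{Aut}H).$$
Let $d$ be the rank of the Sylow $p$-subgroup of $H^{\rm ab}$. Then
$$v(G)=s+v(H),\qquad v(H)=a+b+v(D).\tag{1}$$
We have $d(D)\le r$. By (M1) and (M2), $D$ is a quotient of $M(Q)$, and also of $M(P)$ for a Sylow $p$-subgroup $P$ of $Q$.

**Lemma 1.** *Suppose $v(\operatorname{Aut}G)\le h$.*

1. *Each of $a$, $b$ and $dr$ is at most $h_0$. If $b>0$, then $b+r-1\le h_0$.*
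2. *We have $h_0\le h$. If $s>0$, then $h_0+s+r-1\le h$.*

*Proof.* (1) Inner automorphisms give $a\le h_0$. Since $H$ has no nontrivial abelian direct factor, its group of central automorphisms has order $|\operatorname{Hom}(H,Z(H))|$ [AY, Theorem 1]. Hence
$$dr\le v(\operatorname{Hom}(H^{\rm ab},Z))\le h_0.$$

The group $Z/D$ embeds in $H^{\rm ab}$, so it is also isomorphic to a quotient of $H^{\rm ab}$. Therefore $v(\operatorname{Hom}(Z/D,Z))\le h_0$. If $Z/D$ has a cyclic direct factor of order $p^c>1$, then $\exp Z\ge p^c$. That factor thus has at least $p^{c+r-1}$ homomorphisms to $Z$. Multiplying over the cyclic factors proves the assertions about $b$.

(2) Consider the maps $(x,y)\mapsto(\alpha(x),\gamma(x)\beta(y))$, where $\alpha\in\operatorname{Aut}A$, $\beta\in\operatorname{Aut}H$ and $\gamma\in\operatorname{Hom}(A,Z)$. They form a subgroup of $\operatorname{Aut}G$. If $s>0$, then $v(\operatorname{Hom}(A,Z))\ge r$, and $v(\operatorname{Aut}A)\ge s-1$ by Hilton's theorem [Hi]. ∎

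## 3. The lower bounds in Theorem A

We use Alperin's theorem [Al; Hu, III.12.1]: *if $B$ is maximal among the abelian normal subgroups of exponent dividing $q$ in a $p$-group, then $B$ contains every element $x$ that centralizes $B$ and satisfies $x^q=1$.*

**Lemma 2.** *Suppose a $p$-group $P$ has no elementary abelian normal subgroup of rank greater than $\mu$. Then $P$ has a subgroup $Y$ with $|P:Y|\le p^{2\mu^2}$ and $d(Y)\le\mu$.*

*Proof.* Choose $B_0\le P$ as in Alperin's theorem, and put $Y=C_P(B_0)$. Then $d(B_0)\le\mu$, so
$$|P:Y|\le|B_0|^{d(B_0)}\le p^{2\mu^2}.$$
All solutions of $x^q=1$ in $Y$ lie in $B_0\le Z(Y)$. It therefore suffices to prove the following claim, which for odd $p$ is a theorem of Thompson [Hu, III.12.2].

*Claim.* If all solutions of $x^q=1$ in a $p$-group $Y$ are central, and $\Omega=\{x\in Y:x^p=1\}$, then $d(Y)\le d(\Omega)$.

We use induction on $|Y|$, and may assume $Y\ne1$. Let $B/\Omega$ be maximal among the abelian normal subgroups of $Y/\Omega$ of exponent dividing $q$. Since $B'\le\Omega$ and $p\mid\binom q2$, the map $x\mapsto x^q$ is a homomorphism on $B$. Also, $x^p$ is central in $Y$ for $x\in B$, because $(x^p)^q=1$.

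Let $x\in B$, $g\in Y$ and $y=[x,g]\in B$. From $x^q=(x^g)^q=x^qy^q$ we get $y^q=1$, so $y$ is central. Then $x^p=(x^g)^p=x^py^p$, so $y\in\Omega$. Thus $B/\Omega$ is central in $Y/\Omega$. By Alperin's theorem it contains every solution of $x^q=1$ in $Y/\Omega$. Hence $Y/\Omega$ satisfies the hypothesis of the claim.

Let $E/\Omega$ consist of the elements of order dividing $p$ in $Y/\Omega$. The map $x\mapsto x^p$ is a homomorphism $E\to\Omega\cap\Phi(Y)$ with kernel $\Omega$. For odd $p$ this holds because $E\le B$, and for $p=2$ because $E$ is central. By induction,
$$d(Y/\Omega)\le d(E/\Omega)\le d(\Omega\cap\Phi(Y)).$$
Therefore $d(Y)=d(Y/\Omega)+d\big(\Omega/(\Omega\cap\Phi(Y))\big)\le d(\Omega)$. ∎

**Proposition 3.** *Let $P$ be a $p$-group of order at most $p^h$, and let $D$ be a quotient of $M(P)$ with $d(D)\le r$. Then for every real $\mu>0$,*
$$v(D)\le 2r\left(\frac h\mu+\mu^2\right)+\mu h.$$

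*Proof.* Starting with $P$, repeatedly factor out an elementary abelian normal subgroup of rank greater than $\mu$, for as long as one exists. After $t\le h/\mu$ steps we reach a quotient $\bar P$ to which Lemma 2 applies. Let $Y\le\bar P$ be the subgroup it provides.

Let $K$ be the kernel of $M(P)\to M(\bar P)$, and let $L\le M(P)$ be the preimage of the image of $M(Y)$. Then:

- $K$ has exponent at most $p^{2t}$, by (M3) applied $t$ times;
- $|L/K|\le|M(Y)|\le p^{\mu h}$, by (M1);
- $M(P)/L$ has exponent at most $p^{2\mu^2}$, by (M2).

Map the series $0\le K\le L\le M(P)$ onto $D$. Every section of $D$ has rank at most $r$, so the three resulting factors have orders at most $p^{2tr}$, $p^{\mu h}$ and $p^{2\mu^2r}$. ∎

Now let $|G|=p^n$ and $h=v(\operatorname{Aut}G)$, and use the standing notation. Put $\theta=4/3$ in general, and $\theta=5/4$ if $G$ is powerful. We claim that
$$v(D)\le5h_0^\theta.\tag{2}$$
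If $h_0=0$, then $Q=1$ and $D=1$. Assume $h_0\ge1$. Note that $d=d(H)\ge d(Q)$ and $|Q|\le p^{h_0}$.

Consider first the general case. If $d\le h_0^{1/3}$, then (M1) gives $v(D)\le dh_0\le h_0^{4/3}$. Otherwise Lemma 1 gives $r\le h_0^{2/3}$, and Proposition 3 with $\mu=h_0^{1/3}$ gives (2).

If $G$ is powerful, so is $H$. By the theorem of Lubotzky and Mann, every subgroup of $H$ can be generated by $d(H)$ elements [DDMS, Theorem 2.9]. So $r\le d$, and Lemma 1 gives $r\le h_0^{1/2}$. Proposition 3 with $\mu=h_0^{1/4}$ now gives (2).

Lemma 1 also gives $s\le h-h_0+1$. By (1) and (2),
$$n\le5h^\theta+2h+1.$$
For $n\ge2$ this forces $h\ge1$, and hence $n\le8h^\theta$. Since $8^{1/\theta}<6$, both lower bounds follow. ∎

## 4. The upper bounds in Theorem A

Fix integers $m\ge3$, $e\ge6$, $0\le k\le e$ and $\delta\in\{0,\epsilon\}$. Put
$$R=\mathbb Z/p^e,\qquad\rho=\binom m2,\qquad\Delta=\rho+2m+3.$$

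### The acting group

Let $\Gamma_j$ be the kernel of $\mathrm{SL}_2(\mathbb Z_p)\to\mathrm{SL}_2(\mathbb Z/p^j)$. For $j\ge\epsilon$ it is a uniform pro-$p$ group with $\Phi(\Gamma_j)=\Gamma_j^p=\Gamma_{j+1}$. The map $1+p^jT\mapsto T$ identifies $\Gamma_j/\Gamma_{j+1}$ with $\mathfrak{sl}_2(\mathbb F_p)$, compatibly with $p$-th powers (cf. [DDMS, Chapter 5]).

Let $S$ be the image of $\Gamma_\epsilon$ in $\mathrm{SL}_2(R)$. It is a powerful 3-generator group of order $p^{3(e-\epsilon)}$.

The group $\Gamma_\epsilon$ contains $1+qE_{12}$, $1+qE_{21}$ and $\operatorname{diag}(1+q,(1+q)^{-1})$. Taking commutators, its derived group contains
$$1+q^2(2+q)E_{12},\qquad 1+q^2(2+q)E_{21},$$
and a matrix congruent to $1+q^2(E_{11}-E_{22})$ modulo $q^3$. Suitable powers of these three matrices generate $\Gamma_{\epsilon+3}$ modulo its Frattini subgroup. Hence $S^{\rm ab}$ has exponent dividing $p^3$.

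### The group $G$

Let $V=R^2$, with the determinant form $\omega$, and let $X=V^m$. Let $W=\bigoplus_{1\le i<j\le m}W_{ij}$, where $W_{ij}$ is cyclic of order $p^{e+\delta}$, except that $W_{12}$ has order $p^{e+\delta-k}$. Let $w_{ij}$ be $p^\delta$ times a generator of $W_{ij}$. Thus $w_{ij}$ has order $p^e$, except that $w_{12}$ has order $p^{e-k}$.

Define a group $N$ on the set $X\times W$ by
$$(x,w)(y,z)=\Big(x+y,\ w+z+\sum_{i<j}\omega(x_i,y_j)w_{ij}\Big).$$
Its commutator map is the alternating product
$$\beta(x,y)=\sum_{i<j}\big(\omega(x_i,y_j)+\omega(x_j,y_i)\big)w_{ij}.$$
Since $S$ preserves $\omega$, it acts on $N$, diagonally on $X$ and trivially on $W$. Put $G=N\rtimes S$. Then
$$v(G)=\Delta e-3\epsilon+\delta\rho-k.\tag{3}$$
Let $V_i$ be the $i$-th summand of $X$. We also regard it as the abelian subgroup $V_i\times\{0\}$ of $N$.

**Lemma 4.** *We have $Z(G)=W$, and $G^{\rm ab}$ has exponent dividing $p^3$. If $\delta=0$, then $d(G)\le2m+3$. If $\delta=\epsilon$, then $d(G)\le\Delta$ and $G$ is powerful.*

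*Proof.* Clearly $W$ is central. Since $S$ acts faithfully on $N/W$, every central element has the form $(x,w)\in N$. Given $i$, choose $j\ne i$ with $\{i,j\}\ne\{1,2\}$. The equation $\beta(x,V_j)=0$ gives $\omega(x_i,V)=0$, so $x_i=0$. Thus $Z(G)=W$.

The group $G$ is generated by $S$, the $V_i$ and $W$. Its derived group contains $S'$, the subgroups $[V_i,S]=qV_i$, and $\langle w_{ij}\rangle=p^\delta W$. This proves the assertions about $G^{\rm ab}$ and $d(G)$. If $\delta=\epsilon$, all of these subgroups lie in $G^q$. The generators then commute modulo $G^q$, so $G$ is powerful. ∎

**Proposition 5.** $\log_p|\operatorname{Aut}G|\le3\rho\,d(G)+20me+13m^2$.

*Proof.* Put $\bar G=G/W=X\rtimes S$. The kernel of $\operatorname{Aut}G\to\operatorname{Aut}\bar G$ injects into $\operatorname{Hom}(G^{\rm ab},W)$. By Lemma 4, it has order at most $p^{3\rho d(G)}$.

Let $\mathcal A$ be the image of $\operatorname{Aut}G$ in $\operatorname{Aut}\bar G$. It acts by composition on the set $\operatorname{Hom}(S,\bar G)\times\operatorname{Hom}(\bar G,S)$. Let $\mathcal A_0$ be the stabilizer of the pair consisting of the inclusion and the projection. Counting images of generators gives
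$$|\mathcal A:\mathcal A_0|\le|\bar G|^3|S|^{2m+3}\le p^{6e(2m+3)}\le p^{18me}.$$

An element of $\mathcal A_0$ fixes $S$ pointwise and preserves $X$. It is therefore determined by an $S$-module automorphism $F$ of $X$. Write $F$ as a matrix of $2\times2$ blocks $F_{ji}:V_i\to V_j$. Each block commutes with $qE_{12}$ and $qE_{21}$, so there are scalars $c_{ji}$ with
$$F_{ji}\equiv c_{ji}I\pmod{p^{e-2}}.$$

The subgroup $V_iW$ is abelian, and $F$ comes from an automorphism of $G$. Hence $\beta(FV_i,FV_i)=0$. Evaluating on the standard basis of $V_i$ and taking the $W_{jl}$-component gives
$$2c_{ji}c_{li}\equiv0\pmod{p^{e-2}}\qquad(j<l,\ (j,l)\ne(1,2)).$$
Fix $i$. Since $F$ is invertible, some $c_{ji}$ is a unit. So all but at most two of $c_{1i},\dots,c_{mi}$ vanish modulo $p^{e-3}$.

The $i$-th block column therefore has at most $\binom m2p^{2e}$ possible values modulo $p^{e-3}$. Each value has $p^{12m}$ lifts to $R$. Since $\binom m2\le p^m$, we obtain $|\mathcal A_0|\le p^{m(2e+13m)}$. Multiplying the three bounds proves the proposition. ∎

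### Choice of parameters

Let $n$ be large. For part (1) of Theorem A, take $\delta=0$ and $m=\lfloor n^{1/4}\rfloor$. For part (2), take $\delta=\epsilon$ and $m=\lfloor n^{1/5}\rfloor$. In both cases define $e$ and $k$ by
$$n+3\epsilon-\delta\rho=\Delta e-k,\qquad0\le k<\Delta.$$
As $n\to\infty$ we have $\Delta\sim m^2/2$ and $e\sim2n/m^2\ge2m^2$, uniformly in $p$. So the parameters are admissible once $n$ exceeds an absolute constant $n_0$. By (3), $|G|=p^n$.

Lemma 4 and Proposition 5 give, with absolute implied constants,
$$\log_p|\operatorname{Aut}G|=\begin{cases}O(m^3+n/m)=O(n^{3/4})&\text{in part (1)},\\ O(m^4+n/m)=O(n^{4/5})&\text{in part (2)}.\end{cases}$$
For $n\le n_0$, use the cyclic group and enlarge $C$. This completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

Let $F_p(h)$ be the maximum of $v(G)$ over all groups with $v(\operatorname{Aut}G)\le h$. Then $g_p(h)=F_p(h-1)+1$. Put
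$$\lambda(h)=\lfloor h/2\rfloor^2+2\lfloor h/2\rfloor.$$
We must prove that $F_p(h)=\binom{h+1}2$ for odd $p$ and $h\ge5$, and that $F_2(h)=\lambda(h)$ for large $h$.

For any group $Q$, write $\nu(Q)=v(Q)+v(M(Q))$.

### 5.1. Examples

**Lemma 6.** *If $Q$ has no quotient of order $p$, then $F_p(v(Q))\ge\nu(Q)$.*

*Proof.* Factor the $p'$-part of the multiplier out of a Schur cover of $Q$. This gives a group $E$ with a $p$-subgroup $Z\le E'\cap Z(E)$ such that $E/Z=Q$ and $v(E)=\nu(Q)$. Since $E^{\rm ab}=Q^{\rm ab}$, we have $\operatorname{Hom}(E,Z)=0$.

Choose a prime $\ell\nmid p|E|$. Bryant and Kovács [BK] proved that every subgroup of $\mathrm{GL}_t(\mathbb F_\ell)$, for $t\ge2$, is the group induced on $O/\Phi(O)$ by $\operatorname{Aut}O$ for some finite $\ell$-group $O$. Apply this to a faithful representation of $Q$. The automorphisms of $O$ acting trivially on $O/\Phi(O)$ form a normal $\ell$-subgroup. By the Schur–Zassenhaus theorem, it has a complement isomorphic to $Q$.

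Let $E$ act on $O$ through this complement, and put $G=O\rtimes E$. Then $v(G)=\nu(Q)$, the Sylow subgroup $O$ is characteristic, and $C_G(O)=Z(O)\times Z$.

Suppose $\alpha\in\operatorname{Aut}G$ is trivial on $O$. Then $g^{-1}\alpha(g)\in C_G(O)$ for all $g\in G$. So the automorphism induced on $G/O=E$ is trivial modulo $Z$, and hence trivial because $\operatorname{Hom}(E,Z)=0$. An automorphism trivial on both $O$ and $G/O$ has $\ell$-power order. Therefore $v(\operatorname{Aut}G)\le v(\operatorname{Aut}O)=v(Q)$. ∎

If $U$ is an elementary abelian $p$-group and $T$ is a $p'$-group acting on it, the $p$-part of $M(U\rtimes T)$ is $(\Lambda^2U)_T$.

For odd $p$, take $Q=\mathbb F_p^h\rtimes\{\pm1\}$. The action on $\Lambda^2U$ is trivial, so Lemma 6 gives $F_p(h)\ge h+\binom h2=\binom{h+1}2$.

For $p=2$, take $Q=\mathbb F_4^k\rtimes\mathbb F_4^\times$ with $k=\lfloor h/2\rfloor$. On the $\mathbb F_2$-space $U=\mathbb F_4^k$, a generator of $\mathbb F_4^\times$ has each primitive cube root of unity as an eigenvalue with multiplicity $k$. Hence $\dim(\Lambda^2U)_T=k^2$, and $F_2(h)\ge\lambda(h)$.

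### 5.2. An upper bound for every prime

Suppose $v(\operatorname{Aut}G)\le h$, and return to the standing notation. Put $\psi(t)=\max\{3t,\binom{t+1}2\}$. We first show that
$$v(H)\le\psi(h_0).\tag{4}$$
Let $P$ be a Sylow $p$-subgroup of $Q$. We use (1), (M4) and Lemma 1.

If $b=0$, then $v(H)\le a+\binom a2\le\binom{h_0+1}2$. Suppose $b>0$, so that $h_0\ge1$ and $b+r\le h_0+1$. There are three cases.

- If $P$ is elementary abelian, so is $D$. Then $v(H)\le a+b+r\le2h_0+1\le3h_0$.
- If $r\le2$, Schur's exponent bound gives $v(D)\le a$. Then $v(H)\le3h_0$.
- Otherwise $b\le h_0-2$ and $P$ is not elementary abelian. Then
$$v(H)\le h_0+(h_0-2)+\binom{h_0-1}2+1=\binom{h_0+1}2.$$

This proves (4).

If $r=0$, then $v(H)=a\le h_0$, and Lemma 1 gives $v(G)\le h+1$. If $r>0$, then $s\le h-h_0$. Since $\psi(t)-t$ is nondecreasing on the nonnegative integers, (4) then gives $v(G)\le\psi(h)$. Thus
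$$F_p(h)\le\max\left\{h+1,\ 3h,\ \binom{h+1}2\right\}\qquad(h\ge0).\tag{5}$$
For $h\ge5$ the right side is $\binom{h+1}2$. This proves Theorem B for odd $p$.

### 5.3. The prime 2

Let $p=2$. We use two consequences of the classification of finite simple groups.

- The multiplier of a nonabelian simple group $T$ is generated by two elements [GLS, §6.1]. By (M2) and (M4), $v(M(T))\le v(T)$.
- If $U$ is a faithful irreducible $\mathbb F_2X$-module, then $|H^1(X,U)|<|U|$ [AG, Theorem A].

**Lemma 7.** *Suppose $Q$ has no quotient of order 2. In a chief series of $Q$, let $k$ be the number of factors of order 4. Let $t$ be the sum of $v(N)$ over the factors $N$ that are nonabelian or are 2-groups of order at least 8. Then*
$$\nu(Q)\le k^2+2k+3t+t^2/6.$$

*Proof.* Let $N$ be a minimal normal subgroup of $Q$, and put $I=\nu(Q)-\nu(Q/N)$. By (M3),
$$I\le v(N)+v(M(N)_Q)+v(H_1(Q/N,N^{\rm ab})).$$

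If $|N|$ is odd, then $I\le0$.

If $|N|=2$, then $N$ is central. Since $|Q^{\rm ab}|$ is odd, (M1) gives $|M(Q/N)|=2|M(Q)|$, so $I=0$.

If $N=T^j$ with $T$ nonabelian simple, then $N^{\rm ab}=1$ and $M(N)=M(T)^j$. So $I\le2v(N)$.

Finally, let $|N|=2^w$ with $w\ge2$. Let $j$ be the number of chief factors of $Q/N$ of order $2^w$, and put $Y=C_Q(N)$. The dual module $N^*$ is irreducible, and its endomorphism field has dimension at most $w$ over $\mathbb F_2$. Therefore
$$\dim(\Lambda^2N)_Q\le\dim\operatorname{Hom}_Q(N,N^*)\le w.$$
By duality and the inflation–restriction sequence,
$$\dim H_1(Q/N,N)\le\dim H^1(Q/Y,N^*)+\dim\operatorname{Hom}_Q(Y/N,N^*).$$
The first term is at most $w$ by [AG]. The homomorphisms counted by the second term all factor through a quotient $(N^*)^i$ of $Y/N$ with $i\le j$. That term is therefore at most $jw$, and so $I\le3w+jw$.

When $w=2$ we can do better. The group $Q/Y$ is an irreducible subgroup of $\mathrm{GL}_2(\mathbb F_2)$ with no quotient of order 2, so it has order 3. Hence $H^1(Q/Y,N^*)=0$. Also $\dim\Lambda^2N=1$. Thus $I\le3+2j$.

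Now add these estimates along a chief series. The factors of order 4 contribute at most $\sum_{j<k}(3+2j)=k^2+2k$. If there are $k_w$ factors of order $2^w$ with $w\ge3$, they contribute at most
$$3wk_w+w\binom{k_w}2\le3wk_w+(wk_w)^2/6.$$
Summing over $w$ and including the nonabelian factors proves the lemma. ∎

Suppose $v(\operatorname{Aut}G)\le h$ with $h$ large, and use the standing notation. Note that $\lambda(h)\ge(h^2+2h-3)/4$.

If $s>0$ or $d>0$, Lemma 1 gives $r\le h$. By (1) and Proposition 3 with $\mu=h^{1/3}$,
$$v(G)\le3h+1+5h^{5/3}\le\lambda(h).$$

If $s=d=0$, then $b=0$ and $Q$ has no quotient of order 2. So $v(G)\le\nu(Q)$, and Lemma 7 applies with $2k+t\le h$. If $t=0$, it gives $v(G)\le\lambda(h)$. Otherwise $2\le t\le h$, since nonabelian simple groups have order divisible by 4, and
$$v(G)\le\frac{(h-t)^2}4+(h-t)+3t+\frac{t^2}6.$$
The right side is convex in $t$. Its values at $t=2$ and $t=h$ are $h^2/4+17/3$ and $h^2/6+3h$. Both are less than $\lambda(h)$ for large $h$. This completes the proof of Theorem B. ∎

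## 6. Proof of Theorem C

### Upper bound

Let $|\operatorname{Aut}G|\le x$. Write $|\operatorname{Aut}G|_p=p^{h_p}$ and $y_p=h_p\ln p$, so that $\sum_p y_p\le\ln x$.

By (5) and §5.3 there is an absolute constant $c$ such that, for all $h\ge1$,
$$F_p(h)\le h^2/2+ch\quad\text{for every }p,\qquad F_2(h)\le h^2/4+ch.$$
Since $4\ln2>2\ln3$, every prime with $h_p\ge1$ satisfies
$$\ln|G|_p\le\frac{y_p^2}{2\ln3}+cy_p.$$

Suppose instead that $p\mid|G|$ and $h_p=0$. By (4) and (5), $p\nmid|H|$ and $|A|_p=p$. Taking the product over these primes, we get $\prod(p-1)\le|\operatorname{Aut}A|\le x$, and hence $\prod p\le2x^2$. Altogether,
$$\ln|G|\le\frac{(\ln x)^2}{2\ln3}+(c+2)\ln x+\ln2.$$

### Lower bound

As in Section 4, we control the automorphisms of a group through an alternating product.

Let $m\ge6$, and let $U=\mathbb F_3^m$ have basis $u_1,\dots,u_m$, with indices read modulo $m$. In $\Lambda^2U$ put
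$$K_0=\langle u_i\wedge u_{i+1}:1\le i\le m\rangle,\qquad\kappa=u_1\wedge(u_3+\dots+u_{m-1})+u_2\wedge u_m,$$
and let $K=K_0\oplus\langle\kappa\rangle$.

**Lemma 8.** *The stabilizer of $K$ in $\mathrm{GL}(U)$ has order at most 32.*

*Proof.* The coordinates of a decomposable bivector satisfy the Plücker relations
$$c_{ij}c_{kl}-c_{ik}c_{jl}+c_{il}c_{jk}=0.$$
The relation for the indices $1,2,4,m$ shows that every decomposable element of $K$ lies in $K_0$. So the stabilizer preserves $K_0$.

The $m$-cycle contains no 4-cycle. Hence, for a decomposable element of $K_0$, the coordinates on any two disjoint edges of the cycle have product zero. On a subspace of decomposable elements, one of these two coordinates must vanish identically, since a vector space is not a union of two proper subspaces. So the maximal subspaces of $K$ consisting of decomposable elements are the planes
$$\Pi_i=\langle u_{i-1}\wedge u_i,\ u_i\wedge u_{i+1}\rangle.$$

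Now $\langle u_i\rangle=\{u:u\wedge\Pi_i=0\}$. Thus every $g$ in the stabilizer is monomial, and its permutation preserves the cycle. The support of $\kappa$ contains no edge of the cycle, so $g\kappa=\pm\kappa$. Vertex 1 is the only vertex lying on more than one edge of that support. The permutation therefore fixes 1, which leaves at most two permutations. If $g$ is diagonal, its entries in positions $3,\dots,m-1$ are equal, which leaves at most $2^4$ choices. ∎

Put $W=\Lambda^2U/K$, and define a group $N$ on $U\times W$ by
$$(u,w)(u',w')=(u+u',\ w+w'+u\wedge u').$$
Let $\tau$ be the automorphism $(u,w)\mapsto(-u,w)$, and put $G=N\rtimes\langle\tau\rangle$. Then $Z(G)=W$ and $G'=N$. In particular $\operatorname{Hom}(G,W)=0$, so $\operatorname{Aut}G$ acts faithfully on $G/W=U\rtimes\langle\tau\rangle$.

An automorphism of $G$ is thus determined by its action on $U$ and by the image of $\tau$ in $G/W$. The action on $U$ preserves $K$, which is the kernel of the commutator map $\Lambda^2U\to W$. There are at most $3^m$ possible images of $\tau$. Hence
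$$|\operatorname{Aut}G|\le32\cdot3^m,\qquad|G|=2\cdot3^{\binom m2-1}.$$
Taking $m=\lfloor\log_3(x/32)\rfloor$ gives $f(x)\ge x^{\frac12\log_3x-O(1)}$. This completes the proof of Theorem C. ∎
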